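\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\e}{{\mathbf e}}
\newcommand{\Lip}{{\mathrm{Lip}}}
\newcommand{\SL}{{\mathrm{SL}}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Absolutely continuous spectrum is dense]{Density of purely absolutely continuous spectrum for almost periodic Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Is every Bohr almost periodic function on the line a uniform limit of almost periodic potentials whose Schr\"odinger operators have purely absolutely continuous spectrum? For limit periodic functions, this has been known since 1981. We show that the answer is yes in general, and that no new frequencies are needed.
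\end{abstract}
\maketitle

\section{Introduction}
This paper is concerned with Schr\"odinger operators
\[
H_V=-\frac{d^2}{dx^2}+V(x)
\]
on $L^2(\R)$. Unless we say otherwise, a \textit{potential} is a real, bounded, uniformly continuous function, and $\|V\|$ is its supremum norm. Almost periodicity is understood in the sense of Bohr. The \textit{frequency module} of an almost periodic function is the additive group generated by its Fourier exponents.

Periodic potentials have purely absolutely continuous spectrum, and so does a dense set of limit periodic potentials, by the work of Avron--Simon, Chulaevsky, and Moser \cite{AS,Chu,Mo}. A potential with two rationally independent frequencies, however, is not a uniform limit of periodic ones. Here, absolutely continuous spectrum has been obtained from KAM theory, for analytic potentials at small coupling or high energy \cite{DS,El}, and from inverse spectral theory, under assumptions on the spectrum \cite{LevCl,SY}. On the other hand, large quasi-periodic potentials can have pure point spectrum at low energies \cite{FSW}, and a generic continuous quasi-periodic potential has no absolutely continuous spectrum at all. This last result is due to Damanik--Lenz \cite{DL} and, in the discrete case, to Avila--Damanik \cite{AD}.

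Our main result says that the density statement nevertheless holds without any restriction.
\begin{Theorem}
\label{T1.1}
Let $V$ be an almost periodic potential and $\eta>0$. Then there is an almost periodic potential $W$ with $\|W-V\|<\eta$ such that $H_W$ has purely absolutely continuous spectrum. The frequency module of $W$ can be taken inside that of $V$.
\end{Theorem}
There is no arithmetic condition, the number of frequencies may be infinite, and $V$ may be large. In particular, an arbitrarily small quasi-periodic perturbation turns the entire localized spectrum of the operators from \cite{FSW} into absolutely continuous spectrum.

The closest earlier result that we know of is due to Avila--Bochi--Damanik \cite[Theorem 7]{ABD}. They consider discrete operators over a Diophantine translation of a torus and prove that a dense set of continuous sampling functions has \textit{some} absolutely continuous spectrum. We will use two of their theorems on cocycles. For the opposite spectral type, Damanik--Gorodetski \cite{DG} showed, again in the discrete case, that small limit periodic perturbations can produce pure point spectrum.

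We will prove a more precise statement. Let $\Omega$ be the hull of an almost periodic function that is not periodic. This is a compact metrizable abelian group that contains $\R$ as a dense subgroup. We identify a real $V\in C(\Omega)$ with its restriction to $\R$, and we write $V_\omega(x)=V(\omega+x)$. For an open set $O\subset\R$, let $\RR(O)$ be the set of potentials that are \textit{reflectionless} on $O$; the definition is recalled in Section 2. The spectrum of such an operator is purely absolutely continuous on $O$.
\begin{Theorem}
\label{T1.2}
Let $\omega_1,\omega_2,\ldots\in\Omega$. For a dense set of $V\in C(\Omega)$, there is an open set $O\subset\R$ such that $V\in\RR(O)$ and, for every $n$, the spectral projection of $H_{V_{\omega_n}}$ onto $\R\setminus O$ is zero.
\end{Theorem}
Theorem \ref{T1.1} follows by taking $\omega_1=0$, since the periodic case is trivial. As the spectrum does not depend on $\omega$, Lemma \ref{L2.1} below also gives the following statement about the whole hull.
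\begin{Corollary}
\label{C1.3}
For a dense set of $V\in C(\Omega)$, the spectrum is the closure of an open set of energies at which all solutions are bounded, and $\sigma_{ac}(H_{V_\omega})=\sigma(H_{V_\omega})$ for every $\omega\in\Omega$.
\end{Corollary}
Theorem \ref{T1.2} excludes singular spectrum at countably many prescribed phases. We make no such claim about almost every phase.

Since periodic approximations are not available, we keep the potential exactly reflectionless on a growing union of intervals. Each step has two parts. We first make the remaining spectral mass atomic, and we then spread a fixed fraction of each of finitely many atoms over a new, very short reflectionless interval. The main difficulty is to do this by arbitrarily small perturbations and without damaging the old intervals.

The plan is as follows. In Section 2, we collect some facts on reflectionless potentials and reduce Theorem \ref{T1.2} to the step just described. Section 3 deals with perturbations at finitely many energies. Section 4 contains our main tool, a Newton scheme that corrects almost reflectionless potentials. The two parts of the step are carried out in Sections 5 and 6.

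\section{Reflectionless potentials}
In this section, potentials may be just bounded and measurable. For $z\notin\R$, let $\psi_\pm(x,z)$ be the solutions of $-\psi''+V\psi=z\psi$ that are square integrable near $\pm\infty$. Then $m_\pm=\pm\psi_\pm'/\psi_\pm$ are Herglotz functions of $z$. Put
\[
m_V(x,z)=\begin{cases} m_+(x,z) & z\in\C^+\\ -m_-(x,z) & z\in\C^- .\end{cases}
\]
This function takes values in $\C^+$ and solves the Riccati equation
\begin{equation}
\label{ric}
m'+m^2=V-z .
\end{equation}
We say that $V\in\RR(O)$ if $m_V(0,\cdot)$ has a holomorphic extension to $\C^+\cup O\cup\C^-$. The extension still takes values in $\C^+$, by the minimum principle. By applying transfer matrices, we see that the same then holds at every $x$. We allow $O=\emptyset$.

Let $G(x,y;z)$ be the Green function of $H_V$, and let $\mu_V$ be the spectral measure of the vector $G(\cdot,0;i)$. Then $(1+\lambda^2)\,d\mu_V(\lambda)$ is the measure of the Herglotz function
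\[
G(0,0;z)=-\frac{1}{m_+(0,z)+m_-(0,z)} .
\]
If $E$ is an eigenvalue, with real normalized eigenfunction $\varphi$, then $\mu_V(\{E\})=\varphi(0)^2/(1+E^2)$.
\begin{Lemma}
\label{L2.1}
(a) The set $\{V\in\RR(O):\|V\|\le M\}$ is translation invariant and weak-$*$ compact. On this set, $m_V(0,\cdot)$ and $\mu_V$ depend continuously on $V$, with respect to locally uniform and weak convergence, respectively.\\
(b) If $V\in\RR(O)$, then $H_V$ is purely absolutely continuous on $O$, all solutions are bounded at each $\lambda\in O$, and
\begin{equation}
\label{dens}
d\mu_V(\lambda)=\frac{d\lambda}{2\pi(1+\lambda^2)\Im m_V(0,\lambda)}\qquad(\lambda\in O).
\end{equation}
\end{Lemma}
\begin{proof}
Under bounded weak-$*$ convergence of potentials, transfer matrices converge locally uniformly, and hence so do the Weyl functions off the real line. This gives the weak convergence of the measures, including that of their total masses $\Im G(0,0;i)$. The remaining claims of (a) follow because holomorphic functions with values in $\C^+$ form a normal family.

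On $O$, the boundary value of $G(x,x;\cdot)$ is $i/(2\Im m_V(x,\cdot))$, which gives the absolute continuity and \eqref{dens}. By (a), $m_V(x,\lambda)$ stays in a compact subset of $\C^+$ as $x$ varies. The solution $\psi=\exp\int m_V$ has constant Wronskian $|\psi|^2\Im m_V$, so $\psi$ and $\overline\psi$ are bounded.
\end{proof}
We record two consequences of (a). First, $\mu_V(\R)$ is continuous in $V$, and the mass of an open set is lower semicontinuous. Second, let $U,V\in\RR(O)$ be bounded by $M$, and let $z$ vary in a compact subset of $\C^+\cup O\cup\C^-$. Then $m_V(x,z)$ lies in a fixed compact subset of $\C^+$, and $|m_U-m_V|\to 0$ as $\|U-V\|\to 0$, uniformly in all other variables.

Here is the step that was described in the introduction. It will be proved in Section 6.
\begin{Proposition}
\label{P2.2}
There is an absolute constant $c_0\in(0,1)$ with the following property. Let $V\in C(\Omega)\cap\RR(O)$, let $S\subset O$ be compact, and let $\eta>0$. Then there are an open set $\widetilde O\supset S$ and $\widetilde V\in C(\Omega)\cap\RR(\widetilde O)$ with $\|\widetilde V-V\|<\eta$ and
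\[
\mu_{\widetilde V}(\R\setminus\widetilde O)\le(1-c_0)\mu_V(\R\setminus O)+\eta .
\]
\end{Proposition}
\begin{proof}[Proof of Theorem \ref{T1.2}]
By applying Proposition \ref{P2.2} finitely many times, we can improve its conclusion to $\mu_{\widetilde V}(\R\setminus\widetilde O)<\eta$. We can also do this at any phase, because $C(\Omega)\cap\RR(O)$ is invariant under $V\mapsto V_\omega$.

List the points $\omega_n+x$ with $x\in\mathbb Q$ in a sequence $\tau_k$, so that each of them occurs infinitely often. Starting from an arbitrary $V^{(0)}\in C(\Omega)$, construct potentials $V^{(k)}\in C(\Omega)$ and compact sets $S_1\subset S_2\subset\ldots$ such that $V=V^{(k)}$ is reflectionless on a neighborhood of $S_k$ and satisfies
\[
\mu_{V_{\tau_k}}(\R\setminus\operatorname{int}S_k)<1/k .
\]
This inequality is an open condition on $V$. So if the perturbations decrease fast enough, the limit $V$ is as close to $V^{(0)}$ as we wish and satisfies all these inequalities. By Lemma \ref{L2.1}, it is reflectionless on $O=\bigcup\operatorname{int}S_k$. The spectral projection of $H_{V_{\omega_n}}$ onto $\R\setminus O$ now annihilates its Green functions $G(\cdot,x;i)$, $x\in\mathbb Q$, and these span a dense subspace.
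\end{proof}

\section{Perturbations at finitely many energies}
Primes denote derivatives along the flow, and $C^1(\Omega)$ consists of the continuous functions that have a continuous derivative in this sense. We write $\|w\|_{\Lip}$ for the sum of $\|w\|$ and the Lipschitz constant of $w$ along the flow. Put
\[
A_V(z)=\begin{pmatrix}0&1\\V-z&0\end{pmatrix},\quad
N=\begin{pmatrix}0&0\\1&0\end{pmatrix},\quad
J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\quad
\e=\begin{pmatrix}1\\i\end{pmatrix}.
\]
If $y'=Ay$, then $gy$ solves the \textit{gauge equivalent} system with coefficient matrix
\[
g[A]=gAg^{-1}+g'g^{-1}.
\]

Call $T>0$ \textit{admissible} if $e^{2\pi ix/T}$ extends to a character of $\Omega$, and let $\Sigma_T$ be the kernel of this character. Continuous $T$-periodic functions then belong to $C(\Omega)$. The frequency module is not cyclic and hence dense in $\R$, so there are arbitrarily large admissible $T$. The group $\Sigma_T$ is infinite, and translation by $T$ is minimal on it. The \textit{$T$-cells} $\omega+[-T/2,T/2]$, $\omega\in\Sigma_T$, cover $\Omega$ and overlap only at their endpoints. We fix one admissible $T_0$ once and for all.

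Recall that $E\notin\sigma(H_V)$ precisely if $A_V(E)$ is uniformly hyperbolic \cite{Jo}.
\begin{Lemma}
\label{L3.1}
Let $V\in C(\Omega)$, $E\in\R$, and $\epsilon>0$.\\
(a) There is a continuous $\Phi:\Omega\to\mathfrak{sl}(2,\R)$ with $\|\Phi\|<\epsilon$ such that $A_V(E)+\Phi$ is uniformly hyperbolic.\\
(b) If $E\in\sigma(H_V)$, then we can instead achieve that $A_V(E)+\Phi=\Theta[\theta J]$. Here $\theta\in C(\Omega)$ is real, and $\Theta\in C^1(\Omega,\SL(2,\R))$ is lower triangular with positive diagonal.
\end{Lemma}
\begin{proof}
We use \cite[Theorems 1, 2]{ABD}. For continuous $\SL(2,\R)$ cocycles over a minimal translation of an infinite compact metrizable abelian group, these give the following. A cocycle that is homotopic to a constant is a uniform limit of uniformly hyperbolic ones. A cocycle that is not uniformly hyperbolic is a uniform limit of cocycles that are continuously conjugate to $\mathrm{SO}(2)$-valued ones.

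Apply this to the transfer matrix across a $T_0$-cell, which is a cocycle over $\Sigma_{T_0}$ and homotopic to $I$. A small perturbation multiplies it from the right by $e^{L(\omega)}$, with $L$ small. We realize this perturbation by multiplying the fundamental matrix on the cell by $e^{a(x)L(\omega)}$, where $a$ increases smoothly from $0$ to $1$ and is constant near the endpoints. This produces $\Phi$.

In case (b), the perturbed system has a continuous invariant family of complex lines, spanned by $(1,h)^t$ with $\Im h>0$. Take
\[
\Theta=\begin{pmatrix}s&0\\ s\Re h&1/s\end{pmatrix},\qquad s=(\Im h)^{-1/2}.
\]
Then $\Theta\e=s(1,h)^t$, so the real trace free matrix $\Theta^{-1}[A_V(E)+\Phi]$ has $\e$ as an eigenvector. It is thus a multiple of $J$.
\end{proof}
We want to realize such matrix perturbations, at several energies simultaneously, by one change of the potential. This is a nondegenerate problem if the products of solutions are linearly independent, which is not always the case (think of $V=0$). Call $V\in C(\Omega)$ \textit{rough} if, for every $\omega\in\Sigma_{T_0}$, the function $V_\omega$ is not Lipschitz on any neighborhood of $0$.
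\begin{Lemma}
\label{L3.2}
Let $V$ be rough, let $E_1,\ldots,E_r\in\R$ be distinct, and let $M>0$. There are $\epsilon_0,C>0$ with the following property. Let $U\in C(\Omega)$ satisfy $\|U-V-w\|\le\epsilon_0$ for some $w$ with $\|w\|_{\Lip}\le M$. Let $\Phi_j:\Omega\to\mathfrak{sl}(2,\R)$ be bounded by $\epsilon\le\epsilon_0$, and assume that $\omega\mapsto\Phi_j(\omega+\cdot)$ is continuous as a map into $L^1_{loc}$. Then there are $W\in C(\Omega)$ and continuous $G_j:\Omega\to\SL(2,\R)$, absolutely continuous along the flow, with $\|W\|_{\Lip}+\|G_j-I\|\le C\epsilon$ and
\[
A_{U+W}(E_j)=G_j[A_U(E_j)+\Phi_j]\qquad(j=1,\ldots,r).
\]
If $\Phi_j$ is continuous, then $G_j\in C^1(\Omega)$.
\end{Lemma}
\begin{proof}
Work on one $T_0$-cell. Let $Y_j$ be the fundamental matrix of $A_U(E_j)$ that equals $I$ at the left endpoint, and let $(u_j,v_j)$ be its first row. We claim that if $U-V$ is Lipschitz, then the $3r$ functions $u_j^2,u_jv_j,v_j^2$ are linearly independent on every neighborhood of the midpoint.

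Suppose that $\sum q_j=0$ there, where $q_j$ is a combination of the three products at $E_j$ and not all $q_j$ vanish. Each $q_j''-2Uq_j$ is continuously differentiable, and
\[
(q_j''-2Uq_j)'=(2U-4E_j)q_j' .
\]
So if $\sum E_j^{k-1}q_j=0$, then $\sum E_j^kq_j$ is constant. By Vandermonde's determinant, we eventually reach a constant $c\ne 0$. But then $-2cU=\sum E_j^k(q_j''-2Uq_j)$ is continuously differentiable, contrary to roughness.

Fix a smooth $\chi\ge0$ that is positive at the midpoint and vanishes near the endpoints. Let $W$ be $\chi$ times a linear combination of the $3r$ products, and let $Y_j^W$ be the fundamental matrices for $U+W$. Consider the map that sends the coefficients of $W$ to the values of $\log(Y_j^{-1}Y_j^W)$, $j=1,\ldots,r$, at the right endpoint. Its derivative at zero is given by the integrals $\int WY_j^{-1}NY_j$. Up to signs and order, this is the Gram matrix of the products in $L^2(\chi\,dx)$.

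The restrictions of the functions $V+w$ to the cells lie in a compact set of continuous functions, to each of which our claim applies. Thus the Gram matrix has a uniformly bounded inverse if $\epsilon_0$ is small. The second derivatives of the map are uniformly bounded too. By the inverse function theorem, there are unique small coefficients, of size $O(\epsilon)$, for which $Y_j^W$ agrees at the right endpoint with the fundamental matrix $Y_j^\Phi$ of $A_U(E_j)+\Phi_j$, for all $j$. They depend continuously on the cell. Now $G_j=Y_j^W(Y_j^\Phi)^{-1}$ equals $I$ at both endpoints and has the required properties.
\end{proof}

\section{Approximation by reflectionless potentials}
Our goal in this section is to show that an almost reflectionless potential is uniformly close to a reflectionless one. We use a Newton scheme with counterterms, in the tradition of Moser \cite{Mo67}. The linear step is an infinitesimal version of the dressing method \cite{ZS}, localized in energy with an almost analytic cutoff, as in the Helffer--Sj\"ostrand formula \cite{HS}. It is essential that the estimates be independent of the lengths of the new intervals, and the following definitions are designed for this purpose.

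Fix $M\ge1$. A \textit{window} consists of a compact set $S\subset\R$, a scale $\gamma\in(0,1]$, a radius $\rho\in(0,1]$, and a continuous weight $p:\Omega\to(0,M]$. We write
\[
D(t)=\{z\in\C:\dist(z,S)<\gamma t\}.
\]
Only two kinds will occur: \textit{ordinary} windows, with $\gamma=1$ and $p=1$, and \textit{narrow} windows, for which $S$ is a single point.

A \textit{frame} on a window is a function $B:\Omega\times D(\rho)\to\SL(2,\C)$ that is holomorphic in $z$ and real for real $z$, with $B$ and $B'$ continuous. Writing $b=B\e=(b_1,b_2)^t$, we also require that
\begin{equation}
\label{frame}
\begin{gathered}
\gamma\|B\|^2\le Mp,\qquad \gamma\rho\,\|B^{-1}\partial_zB\|\le\frac1{100},\\
\gamma\int_{\mathcal I}|b_1|^2\ge\frac1M\int_{\mathcal I}p-M
\end{gathered}
\end{equation}
for all orbit segments $\mathcal I$. Given $U\in C(\Omega)$, decompose
\[
B^{-1}[A_U(z)]=\theta J+F,
\]
with $\theta$ scalar and $F$ symmetric and trace free. The \textit{error} of the frame for $U$ is $\sup\|F\|/p$.
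\begin{Lemma}
\label{L4.1}
If the error is small enough, depending only on $M$ and $\rho$, then, with $y=\Im z/\gamma$,
\begin{equation}
\label{dich}
\operatorname{sgn}(y)\int_{\mathcal I}\Im\theta\ge c|y|\int_{\mathcal I}p-C .
\end{equation}
Here $c,C>0$ depend only on $M$. If the error is zero, then $U$ is reflectionless on $D(\rho)\cap\R$, and $\Im m_U=|b_1|^{-2}$ on this set.
\end{Lemma}
\begin{proof}
Let $\Xi=B(\overline z)^{-1}B(z)$. Then $B^*JB=J\Xi$, and \eqref{frame} gives $\|\Xi-I\|\le|y|/(20\rho)$. Hence $\kappa=\Im(\overline b_1b_2)=\frac12\e^*\Xi\e$ lies between $1/2$ and $2$. From $b'=A_Ub-i\theta b-BF\e$, we obtain
\[
\kappa'=-\gamma y|b_1|^2+2\kappa\Im\theta-\Re(\e^*\Xi F\e).
\]
Since $\e^*F\e=0$, the last term is at most $|y|\,\|F\|/(10\rho)$ in absolute value. Divide by $\kappa$ and integrate to get \eqref{dich}.

If $F=0$, then $b\exp(i\int\theta)=(\psi,\psi')^t$ is a solution. The function $\Im(\overline\psi\psi')$ is positive and has derivative $-\Im z\,|\psi|^2$. So $\psi$ is square integrable near $\pm\infty$ if $\pm\Im z>0$. In other words, $b_2/b_1$ is the required extension of $m_U$. Finally, $\kappa=1$ for real $z$.
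\end{proof}
This proof still works if, in \eqref{frame}, we replace $M$ by $2M$ and $1/100$ by $1/50$. We will tacitly allow this for the frames produced below.

Now suppose that we are given at most one ordinary window and $r\ge0$ distinct real energies $E_1,\ldots,E_r$, some of which may be centers of narrow windows. Assume that for some $\Delta\in(0,1]$, the discs $|z-E_j|<2\Delta$ and the $2\Delta$-neighborhood of the ordinary domain $D(\rho)$ are pairwise disjoint, and that the narrow windows have $\gamma\le\Delta$. If $r\ge1$, we also fix a rough $V$.
\begin{Proposition}
\label{P4.2}
There are $\epsilon_1,C>0$, depending only on $M$, $\Delta$, $V$, the energies $E_j$, and the sets $S$ and radii $\rho$, with the following property. Suppose that $U\in C(\Omega)$, $\|U\|\le M$, has a frame $B$ with error at most $\epsilon\le\epsilon_1$ on each window. If $r\ge1$, suppose also that $\|U-V-w\|\le\epsilon_1$ for some $w$ with $\|w\|_{\Lip}\le M$. Then there is $\widetilde U\in C(\Omega)$ with $\|\widetilde U-U\|\le C\epsilon$ such that:\\
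(a) On each $D(\rho/2)$, $\widetilde U$ has a frame $gBh$ with zero error, where $\|g-I\|+\|h-I\|\le C\epsilon$.\\
(b) If there are no narrow windows, then $\|\widetilde U-U\|_{\Lip}\le C\epsilon$, and $A_{\widetilde U}(E_j)$ is gauge equivalent to $A_U(E_j)$ over $\Omega$, for all $j$.\\
(c) If $r=0$, then $\Omega$ may be any compact metric space with a continuous flow. The values of $\widetilde U$ on an orbit depend only on those of $U$ and $B$ on this orbit, and $\widetilde U=U$ on orbits where $F=0$.
\end{Proposition}
\begin{proof}
We first improve one window, which we call \textit{active}. Let $0<\delta\le\rho/8$, and assume that $\epsilon\delta^{-4}$ is small. Abbreviate $\epsilon_*=\epsilon\delta^{-2}$, $A=A_U$, and $\nabla_zX=X'-[A(z),X]$. No constant below depends on $\epsilon$, $\delta$, the scales, or the weights.

\textit{The linear equation.} For nonreal $z$, we solve $X'-[\theta J,X]=F$ for a symmetric trace free $X$. In the basis $\e\e^t,\overline\e\,\overline\e^t$, the equation reads $X_\pm'\mp2i\theta X_\pm=F_\pm$. By \eqref{dich} and the bound $\|F\|\le\epsilon p$, variation of constants gives a unique bounded solution. It is continuous in $(\omega,z)$ and satisfies
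\[
\|X\|\le C\epsilon/|y|,\qquad X(\overline z)=\overline{X(z)} .
\]
With $\mathcal X=BXB^{-1}$ and $\mathcal F=BFB^{-1}$, we have $\nabla_z\mathcal X(z)=\mathcal F-[\mathcal F,\mathcal X]$.

Write $z=\gamma(s+iy)$. Take a smooth real cutoff $\chi_0(s,y)$ that is even in $y$, equal to $1$ on $D(\rho-\delta)$, and compactly supported in $D(\rho)$, with $k$th derivatives $O(\delta^{-k})$. Then $\chi=\chi_0+iy\partial_s\chi_0$ satisfies $|\overline\partial\chi|\le C|y|\delta^{-2}/\gamma$. Define
\[
Y(z)=\frac1\pi\iint\frac{\overline\partial\chi(\zeta)\mathcal X(\zeta)}{z-\zeta}\,d^2\zeta,\qquad
Y_1=\frac1\pi\iint\overline\partial\chi(\zeta)\mathcal X(\zeta)\,d^2\zeta .
\]
The matrix $Y_1$ is real. The function $Y$ is holomorphic off the support of $\overline\partial\chi$ and real for real $z$. Since $A(z)=A(\zeta)-(z-\zeta)N$, the Cauchy--Pompeiu formula gives
\begin{equation}
\label{dress}
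\nabla_zY(z)=\chi(z)\mathcal F(z)+[N,Y_1]+Y_2(z),
\end{equation}
where $Y_2$ is defined like $Y$, with $-[\mathcal F,\mathcal X]$ in place of $\mathcal X$. The point is that $[N,Y_1]$ does not depend on $z$.

For $z\in D(\rho-\delta)$, we use the norm $|P|_B=\|B(z)^{-1}PB(z)\|$. By \eqref{frame}, $B(z)^{-1}B(\zeta)$ is bounded, for both kinds of windows, and $|N|_B\le Cp/\gamma$. The domain of integration has diameter $O(\gamma)$. Hence
\[
|Y|_B\le C\epsilon_*,\quad |Y_1|_B\le C\gamma\epsilon_*,\quad |Y_2|_B\le C\epsilon_*^2p,\quad |\nabla_zY|_B\le C\epsilon_*p .
\]
Call $z$ \textit{distant} if $\dist(z,D(\rho))\ge\Delta$. Since $\|B\|^2\le C/\gamma$, we have, for such $z$,
\[
\|Y\|+\|Y_1\|+\|\nabla_zY\|\le C\epsilon_*,\qquad \|Y_2\|\le C\epsilon_*^2 .
\]
Now $e^Y[A]=A+\int_0^1e^{tY}(\nabla_zY)e^{-tY}\,dt$. So \eqref{dress} shows that
\begin{equation}
\label{step}
A(z)+[N,Y_1]=e^{Y(z)}\big[A(z)-\chi(z)\mathcal F(z)+Q(z)\big],
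\end{equation}
where $Q$ is holomorphic in both regions, $|Q|_B\le C\epsilon_*^2p$ on $D(\rho-\delta)$, and $\|Q\|\le C\epsilon_*^2$ for distant $z$.

\textit{Return to a Schr\"odinger equation.} Let $(\alpha,\beta)$ be the first row of $Y_1$, and put $L=I-\beta N$. A calculation shows that
\[
L\big[A(z)+[N,Y_1]\big]=A_{\widehat U}(z),\qquad \widehat U=U+2\alpha-\beta'+\beta^2 .
\]
The upper right entry of $[A,\mathcal X]$ is $-2\mathcal X_{11}$, and $\iint\overline\partial\chi\,\mathcal F=0$. Therefore, $\beta'=-2\alpha+O(\epsilon_*^2)$ and $\widehat U=U+4\alpha+O(\epsilon_*^2)$. If the active window is ordinary, we replace $\widehat U$ by $U+4\alpha$ and absorb the difference into $Q$. In this case, $Y_1'=O(\epsilon_*)$ as well, so $\|\widehat U-U\|_{\Lip}\le C\epsilon_*$.

\textit{The energies $E_j$.} Put $\Gamma(z)=Le^{Y(z)}$. For distant $z$, we now have
\[
A_{\widehat U}(z)=\Gamma(z)[A(z)]+\widehat Q(z),\qquad \widehat Q=\Gamma Q\Gamma^{-1}=O(\epsilon_*^2).
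\]
This remainder would be too large for a narrow window, so we remove its value at the center. Apply Lemma \ref{L3.2} to $\widehat U$, with $\Phi_j=0$ if $E_j$ is the center of the active window and $\Phi_j=-\widehat Q(E_j)$ otherwise. (If $r=0$, let $W=0$.) We obtain $U^+=\widehat U+W$, with $\|W\|_{\Lip}+\|G_j-I\|\le C\epsilon_*^2$, and
\[
A_{U^+}(z)=G_j[A_{\widehat U}(z)+\Phi_j]+(z-E_j)(G_jNG_j^{-1}-N).
\]
If $E_j$ is not the active center, it follows that
\begin{equation}
\label{center}
A_{U^+}(z)=(G_j\Gamma(z))[A(z)]+O(\epsilon_*^2|z-E_j|)\qquad(|z-E_j|\le\Delta).
\end{equation}

As the new frames, take $\Gamma B$ on the ordinary window and $G_j\Gamma B$ on a narrow window centered at $E_j$. On each window, with its own $\gamma$ and $p$, a matrix of size $O(\gamma\epsilon_*^2)$ has $|\cdot|_B$ norm $O(\epsilon_*^2p)$. Also, $A-\mathcal F=B[\theta J]$ in \eqref{step}. So the new error is at most $C\epsilon_*^2$ on the active window, and it has grown by at most $C\epsilon_*^2$ on the others. Each $\theta$ changes by $O(\epsilon_*^2)$.

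Reduce the radius of the active window by $2\delta$. By Cauchy's estimates, every new frame has the form $gBh$, with
\[
\|g-I\|+\|\partial_zg\|+\|h-I\|+\gamma\|\partial_zh\|\le C\epsilon\delta^{-3} .
\]
Indeed, $h=\exp(B^{-1}YB)$ on the active window and $h=I$ on the others. Since $\gamma\|B\|^2\le Cp$, the constants in \eqref{frame} change only by $O(\epsilon\delta^{-3})$.

\textit{Iteration.} In round $n=0,1,\ldots$, make each window active once, with $\delta_n=2^{-n-3}\min\rho$, where the minimum is over the original radii. The errors obey bounds $\epsilon^{(n+1)}=C16^n(\epsilon^{(n)})^2$, with $\epsilon^{(0)}=\epsilon$. If $\epsilon_1$ is small, then $\sum\epsilon^{(n)}\delta_n^{-4}\le C\epsilon$. So the relaxed form of \eqref{frame} and the hypotheses of Lemma \ref{L3.2} hold throughout. The potentials, the frames, and the functions $\theta$ converge uniformly on the domains $D(\rho/2)$, and (a) follows.

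Part (b) follows from the Lipschitz bounds noted above and from \eqref{center} at $z=E_j$. If $r=0$, then all operations are performed along individual orbits, and $X=0$ on an orbit where $F=0$. This gives (c).
\end{proof}
Frames on an ordinary window arise from approximate solutions of \eqref{ric}. Let $m(\omega,z)$ be holomorphic on a fixed symmetric neighborhood of $S$, with values in a fixed compact subset of $\C^+$ and with $m,m'$ continuous. Put $m^\#(z)=\overline{m(\overline z)}$ and
\begin{equation}
\label{mframe}
B=\begin{pmatrix}s&0\\ s(m+m^\#)/2&1/s\end{pmatrix},\qquad s=\left(\frac{m-m^\#}{2i}\right)^{-1/2}.
\end{equation}
Then $B\e=s(1,m)^t$ and $B\overline\e=s(1,m^\#)^t$, and \eqref{frame} holds with $M$ and $\rho$ depending only on the fixed sets. Moreover, $\det(b,A_Ub-b')=s^2(U-z-m^2-m')$, and similarly for $m^\#$. So the error is at most $C\sup|m'+m^2-U+z|$.

In the next statement, a \textit{cutoff} is a smooth function $\chi:\R\to[0,1]$ with $|\chi'|,|\chi''|\le1$.
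\begin{Lemma}[The Gluing Lemma]
\label{L4.3}
Let $O'\Subset O$ be open and $M,\eta>0$. There is $\eta'>0$ such that the following holds for all potentials $V\in\RR(O)$ with $\|V\|\le M$.\\
(a) If $V,u\in C(\Omega)$ and $\|u\|\le\eta'$, then $V+u+w\in\RR(O')$ for some $w\in C(\Omega)$ with $\|w\|_{\Lip}\le\eta$.\\
(b) Let $U_1,\ldots,U_n\in\RR(O)$ be potentials with $\|U_i-V\|\le\eta'$, and let
\begin{equation}
\label{glue}
U(x)=V(x)+\sum_k\chi_k(x)(U_{i_k}-V)(x-a_k),
\end{equation}
where the $\chi_k$ are a locally finite family of cutoffs with disjoint supports. Then $U+w\in\RR(O')$ for some $w$ with $\|w\|_{\Lip}\le\eta$. Moreover, for each $\epsilon>0$ there is an $\ell$, independent of $\chi_k,i_k,a_k$, such that $|w(x)|<\epsilon$ in the following two cases: all $\chi_k$ vanish on $[x-\ell,x+\ell]$, or some $\chi_k$ with $a_k=0$ equals $1$ there.\\
(c) If $V\in C(\Omega)$ and the sum in \eqref{glue} is $\sum_{k\in\Z}(\chi\cdot(U_1-V))(x-kT)$, with $T$ admissible, then $U+w\in C(\Omega)$.
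\end{Lemma}
\begin{proof}
Apply Proposition \ref{P4.2} with $r=0$, $S=\overline{O'}$, and the frame \eqref{mframe}. For (a), take $m=m_V$. For (b), take
\[
m(x,z)=m_V(x,z)+\sum_k\chi_k(x)(m_{U_{i_k}}-m_V)(x-a_k,z).
\]
By Lemma \ref{L2.1} and \eqref{ric}, $m-m_V$ and its $x$ derivative tend to zero near $S$ as $\eta'\to0$, uniformly in all the data. Hence so does the error.

As the underlying flow, use the closure, under locally uniform convergence, of all translates of all triples $(U,m,m')$ that can be formed from the given $V,U_1,\ldots,U_n$. This space is compact by the theorems of Arzel\`a--Ascoli and Montel, and $w$ is a continuous function on it. In the two cases listed in (b), $m$ solves the Riccati equation for $U$ on $[x-\ell,x+\ell]$. If no suitable $\ell$ existed, we would thus find a limit point with $|w|\ge\epsilon$ and $F=0$ on its whole orbit, contrary to Proposition \ref{P4.2}(c).

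In the situation of (c), we can also run the construction on $\Omega$, and it yields the same $w$, again by Proposition \ref{P4.2}(c).
\end{proof}

\section{Point spectrum}
In this section, we make the spectral measure atomic away from the reflectionless set. The new potential need not be almost periodic; only a finite piece of it will be used later.
\begin{Proposition}
\label{P5.1}
Let $V\in C(\Omega)\cap\RR(O)$ be rough. Let $O'\Subset O$ be open, $K\subset\R\setminus\overline O$ compact, and $\eta>0$. Then there is a potential $U\in\RR(O')$ with $\|U-V\|_{\Lip}<\eta$ such that $\mu_U$ is pure point on $K$.
\end{Proposition}
We need an estimate for the inverse problem that is uniform on the whole half line.
\begin{Lemma}
\label{L5.2}
Let $V$ be bounded and continuous on $[0,\infty)$, with Dirichlet spectral measure $\nu$. Let $h$ be a real Borel function with $|h(\lambda)|\le\tau(1+|\lambda|)^{-4}$, $\tau\le1/2$. Then $(1+h)\nu$ is the Dirichlet spectral measure of a potential $U$ with $U(0)=V(0)$ and $\|U-V\|_{\Lip}\le C\tau$. Here $C$ depends only on a bound on $\|V\|$.
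\end{Lemma}
\begin{proof}
Let $s(x,\lambda)$ be the solution with $s(0)=0$, $s'(0)=1$, and put
\[
F(a,b)=\int s(a,\lambda)s(b,\lambda)h(\lambda)\,d\nu(\lambda).
\]
Let $F_x$ be the operator on $L^2(0,x)$ with this kernel. It is a compression of the function $h$ of the half line operator, so $\|F_x\|\le1/2$. We use the Gelfand--Levitan theorem, with $V$ as the reference potential \cite{CS,LevB}. It says that if $k(x,\cdot)=-(1+F_x)^{-1}F(x,\cdot)$, then $U=V+2\frac d{dx}k(x,x)$ has spectral measure $(1+h)\nu$.

Evaluation of a function or its derivative at a point is a bounded functional on the domain of the half line operator, uniformly and continuously in the point. Together with $s''=(V-\lambda)s$, this gives
\[
\sup_a\int|\partial_a^js(a,\lambda)|^2(1+|\lambda|)^{-4}\,d\nu(\lambda)\le C\qquad(j=0,1,2).
\]
Therefore, the function
\[
\Psi(x;a,b)=F(a,b)-\langle F(a,\cdot),(1+F_x)^{-1}F(b,\cdot)\rangle_{L^2(0,x)}
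\]
and its derivatives in $a,b$ up to order two are continuous and uniformly $O(\tau)$. We have $k(x,x)=-\Psi(x;x,x)$, and differentiation of the integral equation gives the usual identity for resolvent kernels,
\[
\partial_x\Psi(x;a,b)=-\Psi(x;a,x)\Psi(x;x,b).
\]
So the first two derivatives of $k(x,x)$ are $O(\tau)$. The first one vanishes at $x=0$ because $s(0,\lambda)=0$.
\end{proof}
\begin{proof}[Proof of Proposition \ref{P5.1}]
Choose open sets $O'\Subset O_3\Subset O_2\Subset O_1\Subset O$. We begin with a version of the barrier method \cite{KMP,SS}.

Let $E\in K$. By Lemmas \ref{L3.1}(a) and \ref{L3.2}, there is a $W$, arbitrarily small in Lipschitz norm, for which $A_{V+W}(E)$ is uniformly hyperbolic. Apply Proposition \ref{P4.2} to $V+W$, with the single energy $E$, the ordinary window $S=\overline{O_1}$, and the frame built from $m_V$. By part (b), we obtain a potential in $\RR(O_1)$, arbitrarily close to $V$ in Lipschitz norm, that has $E$ in its resolvent set. By compactness, the resolvent sets of finitely many such potentials $U_1,\ldots,U_n$ cover $K$.

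For all large $k$, take cutoffs that are supported inside $\pm(2^k,2^{k+1})$ and equal $1$ except within distance $10$ of the endpoints. Use them to glue in $U_i$, where $i\equiv k\bmod n$, without translation. The Gluing Lemma produces a $V_0\in\RR(O_2)$, with $\|V_0-V\|_{\Lip}$ as small as we wish. On the middle thirds of these intervals, $V_0-U_i\to0$ uniformly as $k\to\infty$. Fix a smooth $w_0\ge0$, $w_0\not\equiv0$, that is supported by $[-1,1]$, and let $V_t=V_0+tw_0$.

Let $c_k$ be the midpoint of $(2^k,2^{k+1})$. The Dirichlet problems on $\pm[c_k,c_{k+n}]$ have $O(2^k)$ eigenvalues in any bounded set. So every $E\in K$ outside a null set $\mathcal N$ has distance at least $4^{-k}$ from these eigenvalues, for all large $k$. The set $\mathcal N$ does not depend on $t$.

Let $\psi$ be a polynomially bounded solution for $V_t$ at $E\in K\setminus\mathcal N$, and choose $i$ with $E\notin\sigma(H_{U_i})$. For large $k\equiv i$, consider the potential that equals $V_t$ on one of the two middle thirds and $U_i$ elsewhere. Its spectrum stays a fixed distance away from $E$. Cut off $\psi$ near the ends of this middle third and apply the Combes--Thomas estimate, to see that $|\psi(\pm c_k)|\le Ce^{-c2^k}$. The Dirichlet resolvents then bound the $L^2$ norm of $\psi$ on $\pm[c_k,c_{k+n}]$ by $C4^ke^{-c2^k}$. Hence $\psi\in L^2(\R)$.

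By spectral averaging \cite{CH,Ko}, the spectral measures of $H_{V_t}$ give zero weight to $\mathcal N$ for almost every $t$. Also, nontrivial polynomially bounded solutions exist at spectrally almost every energy \cite{Si}. So $H_{V_t}$ has pure point spectrum on $K$ for almost every $t$. Fix a small such $t$. If $O'$ is empty, we are done.

Otherwise, we must restore the reflectionless property. For this, we use the continuum version of the spectral data from \cite[Section 2]{PR} and \cite[Section 5]{Re}. Let $m_\pm$ be the Weyl functions of $V_t$ at $x=0$, with measures $\nu_\pm$, and put $H=m_++m_-$, $\nu=\nu_++\nu_-$. The data are the Krein function $\xi=\frac1\pi\arg H$ and the density $f=d\nu_+/d\nu$. Being reflectionless amounts to $\xi=f=1/2$. In our case, $m_\pm$ continue holomorphically from $\C^+$ to a fixed neighborhood of $\overline{O_3}$, where they differ from the Weyl functions of $V_0$ by $O(t)$. So $\xi-1/2$ and $f-1/2$ are $O(t)$ in $C^1(\overline{O_3})$.

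Take a smooth $0\le\chi\le1$ with compact support in $O_3$ and $\chi=1$ on $O'$. Let
\[
\widetilde f=f+\chi\cdot(1/2-f),\qquad \widetilde\xi=\xi+\chi\cdot(1/2-\xi)+d .
\]
Here $d$ is smooth, $O(t)$ in $C^1$, compactly supported in $O_3\setminus\operatorname{supp}\chi$, and chosen so that $\int\lambda^j(\widetilde\xi-\xi)\,d\lambda=0$ for $j=0,1,2$. Then
\[
\Pi(z)=\exp\int\frac{\widetilde\xi(\lambda)-\xi(\lambda)}{\lambda-z}\,d\lambda=1+O\big(t(1+|z|)^{-4}\big)
\]
is continuous on the closed upper half plane, and holomorphic and positive on $\R\setminus\operatorname{supp}(\widetilde\xi-\xi)$. The function $\widetilde H=\Pi H$ is a Herglotz function, with Krein function $\widetilde\xi$. Its measure $\widetilde\nu$ equals $\Pi\nu$ off that support and has density $\frac1\pi\Im\widetilde H$ on $O_3$. Since $\Im m_\pm$ are bounded above and below on $O_3$, the measures
\[
\widetilde\nu_+=\widetilde f\,\widetilde\nu,\qquad \widetilde\nu_-=(1-\widetilde f)\,\widetilde\nu
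\]
have the form $(1+h_\pm)\nu_\pm$, with $h_\pm=O(t(1+|\lambda|)^{-4})$.

Lemma \ref{L5.2}, applied on both half lines, gives a potential $U$ with these half line measures and $\|U-V_t\|_{\Lip}=O(t)$. Its Weyl functions satisfy $\widetilde m_++\widetilde m_-=\widetilde H$, because both sides have the same measure and equal $2i\sqrt z+o(1)$ as $z\to i\infty$. On $O'$, the function $\widetilde H$ has continuous, purely imaginary boundary values, and $\widetilde m_+-\widetilde m_-$ is holomorphic because $\widetilde\nu_+=\widetilde\nu_-$ there. By Schwarz reflection, $\widetilde m_+$ continues through $O'$ to $-\widetilde m_-$. So $U\in\RR(O')$.

Finally, $-1/\widetilde H=\Pi^{-1}\cdot(-1/H)$. Thus $\mu_U=\Pi^{-1}\mu_{V_t}$ on $K$, and this measure is pure point.
\end{proof}

\section{From eigenvalues to intervals}
We can now prove Proposition \ref{P2.2}. The idea is to make each eigenfunction one link of an almost periodic chain of resonators. Near the eigenvalue, this chain will act like the free Jacobi matrix, and Proposition \ref{P4.2} will make it exactly reflectionless on a fixed fraction of the resulting band.
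\begin{proof}[Proof of Proposition \ref{P2.2}]
\textit{Step 1: Choice of the eigenvalues.}
Let $\delta=\eta/6$ and $\mu_0=\mu_V(\R\setminus O)$. Enlarge $S$ so that $\mu_V(O\setminus\operatorname{int}S)<\delta$. Choose open sets $S\subset O_4\Subset O_3\Subset O_2\Subset O_1\Subset O$ and a compact set $K\subset\R\setminus\overline{O_1}$ with $\mu_V(\operatorname{int}K)>\mu_0-\delta$. All potentials $W$ in a sufficiently small ball $\mathcal B$ about $V$, of radius less than $\eta$, satisfy
\begin{equation}
\label{ball}
\begin{gathered}
\mu_W(\R)<\mu_V(\R)+\delta,\qquad \mu_W(\operatorname{int}S)>\mu_V(O)-2\delta,\\
\mu_W(\operatorname{int}K)>\mu_0-2\delta .
\end{gathered}
\end{equation}

Let $\varpi(h)=h+\sup_{|x|\le h}\|V_x-V\|$ and $u(x)=\tau\,\varpi(\dist(x,T_0\Z))^{1/2}$. Then $V+u$ is rough for every $\tau>0$, and it stays rough if we add a Lipschitz function. So part (a) of the Gluing Lemma provides a rough $V_0\in C(\Omega)\cap\RR(O_1)$ arbitrarily close to $V$. Proposition \ref{P5.1} then gives a $U\in\RR(O_2)$ with $\mu_U$ pure point on $K$.

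We are going to glue pieces of $U$ into $V_0$, to obtain a $V_1\in\RR(O_3)$, and then into $V_1$, to obtain a $V_2\in\RR(O_4)$. The constants of the Gluing Lemma do not depend on the cutoffs. So we can take $\|U-V_0\|_{\Lip}$ so small that, whatever the cutoffs, both operations are possible, $\|V_2-V_0\|_{\Lip}\le1$, and $U,V_1,V_2$ lie in the concentric ball of half the radius of $\mathcal B$.

By \eqref{ball}, $H_U$ has eigenvalues $E_1,\ldots,E_r\in K$ whose normalized eigenfunctions satisfy $\varphi_j(0)\ne0$ and for which
\begin{equation}
\label{atoms}
\sum\mu_U(\{E_j\})>\mu_0-3\delta .
\end{equation}
All these objects are now fixed. We will choose a small $\epsilon$, then a large $R$, and then a large admissible $T$. The constants in $O(\epsilon)$ will be independent of these three parameters.

\textit{Step 2: The background.}
Use part (c) of the Gluing Lemma to repeat a long piece of $U-V_0$ periodically. This gives $V_1\in C(\Omega)\cap\RR(O_3)$ with $|V_1-U|<\epsilon$ on an interval about $0$ that is so long that $\|(V_1-U)\varphi_j\|_2\le2\epsilon$ for all $j$. Hence $\dist(E_j,\sigma(H_{V_1}))\le2\epsilon$. By Lemma \ref{L3.1}(b), there are $\Theta_j,\theta_j$ with
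\begin{equation}
\label{rot}
\big\|A_{V_1}(E_j)-\Theta_j[\theta_jJ]\big\|\le3\epsilon .
\end{equation}

Now glue $U$ into $V_1$ in the same way, with period $T$. Let $\ell$ be the length that the Gluing Lemma associates with $V_1,U,\epsilon$. Use a cutoff that equals $1$ for $|x|\le R+\ell$ and vanishes for $|x|\ge R+\ell+10$, and put $R_1=R+2\ell+10$. The resulting $V_2\in C(\Omega)\cap\RR(O_4)$ satisfies
\begin{equation}
\label{V2}
\begin{aligned}
|V_2(x)-U(x)|&\le\epsilon &&(|x|\le R),\\
|(V_2-V_1)(\omega+x)|&\le\epsilon &&(\omega\in\Sigma_T,\ R_1\le|x|\le T/2).
\end{aligned}
\end{equation}
The second bound holds for $\omega\in T\Z$ and thus, by density, for all $\omega\in\Sigma_T$. The reason for gluing twice is that the $\Theta_j$ are now independent of $R$ and $T$.

\textit{Step 3: The resonators.}
Fix $j$, drop it from the notation, and put $\gamma=T^{-2}$. We define a matrix $B_0(\omega,x)\in\SL(2,\R)$ for $\omega\in\Sigma_T$, $|x|\le T/2$.

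Fix $P_0\in\SL(2,\R)$ with first column $(\varphi(0),\varphi'(0))^t$. For $|x|\le R_1$, let $P(\omega,x)$ be the fundamental matrix at energy $E$ of the potential
\[
V_2(\omega+x)+1_{[-R,R]}(x)(U-V_2)(x),
\]
with $P(\omega,0)=P_0$. For $\omega=0$, this potential agrees with $U$ on $[-R,R]$. With a parameter $q=q(\omega)$ that will be chosen shortly, put
\[
B_0=P\diag(q^{1/2},q^{-1/2})\qquad(|x|\le R_1).
\]
To continue to the right, factor
\[
\Theta(\omega+R_1)^{-1}P(\omega,R_1)=e^{\beta_0J}\begin{pmatrix}a&a_1\\0&1/a\end{pmatrix},\qquad a>0 .
\]
We can take $\beta_0(\omega)$ to be a continuous real function. Indeed, the matrices $\Theta(\omega)^{-1}P_0$ lie in a contractible set, so the corresponding angle can be lifted at $x=0$ and then continued in $x$. The functions $\beta_0,a,1/a,a_1$ are bounded independently of $T$. Let
\[
\beta(\omega,x)=\beta_0(\omega)+\int_{R_1}^x\theta(\omega+t)\,dt+\kappa(\omega)(x-R_1).
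\]
We choose the continuous function $\kappa$ so that $\beta(\omega,T/2)$ is independent of $\omega$ and congruent to $\pi/2$ modulo $2\pi$. The averages of $\theta$ converge uniformly, so this can be done with $\|\kappa\|\to0$ as $T\to\infty$.

Put $\epsilon'=\epsilon/\|\Theta\|^2$. For $R_1\le x\le T/2$, define
\begin{gather*}
B_0=\Theta(\omega+x)\,e^{\beta J}\begin{pmatrix}d&0\\0&1/d\end{pmatrix}\begin{pmatrix}1&s\\0&1\end{pmatrix},\\
d=\max\{1,\,aq^{1/2}e^{-\epsilon'(x-R_1)}\} .
\end{gather*}
Here $s=a_1/(aq)$ for $x\le T/4$, and $s$ then goes linearly to $0$ at $x=T/2$. The two definitions of $B_0$ agree at $x=R_1$. On $[-T/2,-R_1]$, we proceed symmetrically, except that the final angle is to be congruent to $0$.

Let $(v_1,v_2)$ be the first row of $B_0$. If the maximum with $1$ were omitted from $d$, then $\int v_1^2\,dx$ would equal $q\,n(\omega)$, where
\[
n(\omega)=\int_{|x|\le R_1}P_{11}^2\,dx+\int_{R_1\le|x|\le T/2}a^2e^{-2\epsilon'(|x|-R_1)}(\Theta e^{\beta J})_{11}^2\,dx ,
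\]
with the appropriate $a$ on each side. This continuous function does not depend on $q$, and it is bounded above and away from zero independently of $T$. At $\omega=0$, we have $P_{11}=\varphi$ on $[-R,R]$, so
\[
n(0)\le1+C\sum_\pm\big(\varphi(\pm R)^2+\varphi'(\pm R)^2\big).
\]
This $C$ depends on $\epsilon,\ell,\Theta$, but not on $R$ or $T$. Since $\varphi,\varphi'\to0$, we can fix $R$ so that $n(0)\le2$, for every $j$. Now define
\begin{equation}
\label{q}
q(\omega)=\frac1{\gamma\,n(\omega)},\qquad\text{so that}\qquad\gamma q(0)\ge\frac12 .
\end{equation}

Let $T\to\infty$. Then $q$ is of order $T^2$, so $d=1$ for $|x|\ge R_1+O(\log T)$, and $s\to0$. The entry $v_2$ stays bounded, and the maximum changes $d^2$ by at most $1$. So for large $T$, the integrals over each cell satisfy
\begin{equation}
\label{mass}
\Big|\gamma\int v_1^2-1\Big|\le\epsilon^2,\qquad \gamma\int v_2^2\le\epsilon^2 ,
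\end{equation}
and consecutive cells are related by
\begin{equation}
\label{junction}
B_0(\omega,T/2)=B_0(\omega+T,-T/2)\,J .
\end{equation}
Moreover, $B_0'B_0^{-1}$ is within $2\epsilon$ of $\Theta[\theta J]$ for $|x|>R_1$. By \eqref{rot} and \eqref{V2}, it follows that
\[
B_0'B_0^{-1}=A_{V_2}(E)+\Phi,\qquad\|\Phi\|\le6\epsilon .
\]
The function $\Phi$ has finitely many jumps on each cell, and it depends continuously on the cell in the $L^1$ norm.

We do this for each $j$ and then apply Lemma \ref{L3.2}, with $V_0$ as the rough potential. We obtain a single $V_3=V_2+O(\epsilon)$ in $C(\Omega)$ and, for each $j$, a $G=I+O(\epsilon)$ such that $B_1=GB_0$ is a fundamental matrix of $A_{V_3}(E)$ on each $T$-cell. It still satisfies \eqref{junction}.

Let $(u_1,u_2)$ be the first row of $B_1$. Solutions on an interval of length at least one obey
\begin{equation}
\label{grad}
\sup(u^2+u'^2)+\int u'^2\le C\int u^2 .
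\end{equation}
Hence $\|u_k-v_k\|_2=O(\epsilon)\|u_k\|_2$ on each cell, and \eqref{mass} gives
\begin{equation}
\label{mass2}
\gamma\int u_1^2=1+O(\epsilon),\qquad\gamma\int u_2^2=O(\epsilon^2).
\end{equation}

\textit{Step 4: Frames on the narrow windows.}
For $z=E+\gamma\zeta$, a fundamental matrix of $A_{V_3}(z)$ on a cell is given by $B_1Z$, where
\[
Z'=-\gamma\zeta\begin{pmatrix}-u_1u_2&-u_2^2\\u_1^2&u_1u_2\end{pmatrix}Z,\qquad Z(-T/2)=I .
\]
By \eqref{mass2}, $Z$ is bounded by an absolute constant for $|\zeta|\le1$, and
\[
JZ(T/2)=J(I-\zeta N)+O(\epsilon)=\begin{pmatrix}-\zeta&1\\-1&0\end{pmatrix}+O(\epsilon).
\]
The main term is a transfer matrix of the free Jacobi matrix. On a fixed disc about $\zeta=0$, we can write it as $Qe^{\vartheta J}Q^{-1}$. Here $Q(\zeta)\in\SL(2,\C)$ and $\vartheta(\zeta)$ are holomorphic and real for real $\zeta$, with $Q(0)=I$, $\vartheta(0)=\pi/2$. Define $L(\omega,\zeta)=O(\epsilon)$ by
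\[
e^L=Q^{-1}JZ(T/2)Qe^{-\vartheta J},
\]
and note that $L(\omega,0)=0$. Let $\alpha(x)$ increase smoothly from $0$ to $1$ on $[-T/2,T/2]$, with $\alpha'\le2/T$ and $\alpha'=0$ near the endpoints. Put
\[
B(\omega+x,z)=B_1X,\qquad X=ZQe^{-\alpha\vartheta J}e^{-\alpha L}.
\]
By \eqref{junction}, the value at the right endpoint of a cell is $B_1(\omega+T,-T/2)Q$, which is also the value at the left endpoint of the next cell. Near these points, $B$ solves the equation exactly. So $B$ and $B'$ are continuous on $\Omega$, and
\[
B^{-1}[A_{V_3}(z)]=\alpha'\big(\vartheta e^{\alpha L}Je^{-\alpha L}+L\big)=\alpha'\vartheta J+O(\epsilon/T).
\]

Take the weight $p=1/T+\gamma\|B_1\|^2$, which is continuous on $\Omega$. By \eqref{grad} and \eqref{mass2}, $p$ and its integrals over the cells are bounded independently of $\epsilon,R,T$. The error of $B$ is $O(\epsilon)$.

For small $\epsilon$, the matrix $X$ is bounded by an absolute constant on our fixed disc. By Cauchy's estimate, there is an \textit{absolute} constant $\rho>0$ such that $\rho\|X^{-1}\partial_\zeta X\|\le1/100$ for $|\zeta|<\rho$. This is the second condition in \eqref{frame}. At $\zeta=0$, $X$ is a rotation, so it stays within $1/50$ of a rotation for $|\zeta|<\rho$. Thus $\|B\|\le2\|B_1\|$ and
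\begin{equation}
\label{b1}
|b_1|\ge0.9\,(u_1^2+u_2^2)^{1/2}.
\end{equation}
In particular, $\gamma\int|b_1|^2\ge1/2$ on each cell. The other two conditions in \eqref{frame} follow, with $M$ independent of $\epsilon,R,T$.

\textit{Step 5: Conclusion.}
On the ordinary window $S$, use the frame \eqref{mframe} built from $m_{V_2}$. Since $V_2\in\RR(O_4)$, its constants are uniform by Lemma \ref{L2.1}, and its error for $V_3$ is $O(\epsilon)$. We can also fix $\Delta$ in terms of $S$ and the $E_j$, after reducing the radius of this window if necessary. So the constants of Proposition \ref{P4.2} do not depend on $\epsilon,R,T$, and the Proposition applies to $V_3$ if $\epsilon$ is small.

We obtain $\widetilde V=V_2+O(\epsilon)\in C(\Omega)\cap\mathcal B$. By Lemma \ref{L4.1}, this potential is reflectionless on the disjoint union $\widetilde O$ of a neighborhood of $S$ and the intervals
\[
I_j=(E_j-\gamma\rho/2,\,E_j+\gamma\rho/2).
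\]
Let $\widetilde b=gBh\e$ come from the exact frame on $I_j$, and evaluate it at the point $0\in\Omega$. There, $B_1=GP_0\diag(q^{1/2},q^{-1/2})$, so \eqref{b1} shows that
\[
|\widetilde b_1(0,\lambda)|\ge q(0)^{1/2}\big(0.9\,|\varphi_j(0)|-O(\epsilon)\big)\ge\tfrac12\,q(0)^{1/2}|\varphi_j(0)|
\]
for $\lambda\in I_j$ and small $\epsilon$. Now \eqref{dens}, Lemma \ref{L4.1}, and \eqref{q} give
\[
\mu_{\widetilde V}(I_j)=\int_{I_j}\frac{|\widetilde b_1(0,\lambda)|^2\,d\lambda}{2\pi(1+\lambda^2)}
\ge\frac{\rho\,\gamma q(0)\,\varphi_j(0)^2}{16\pi(1+E_j^2)}\ge c_0\,\mu_U(\{E_j\}),
\]
with the absolute constant $c_0=\rho/(32\pi)$. By \eqref{ball} and \eqref{atoms},
\begin{align*}
\mu_{\widetilde V}(\R\setminus\widetilde O)&\le(\mu_V(\R)+\delta)-(\mu_V(O)-2\delta)-c_0(\mu_0-3\delta)\\
&\le(1-c_0)\mu_0+\eta ,
\end{align*}
as claimed.
\end{proof}

\end{document}
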